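\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}{Conjecture}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}

\title{Lagrangians of Hypergraphs and the Tur\'an Density of Large Steiner Triple Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The Lagrangian of a $3$-uniform hypergraph $H$ is
$$\mu(H)=\max\sum_{\{i,j,k\}\in E(H)}x_ix_jx_k,$$
where ${\bf x}$ ranges over the probability vectors. We prove that, for all large $t$, every $H$ with $\mu(H)>\mu(K_{t-1}^3)$ contains every linear $3$-uniform hypergraph on $t$ vertices. This settles the $3$-uniform case of a conjecture of Yan and Peng. It follows that every sufficiently large Steiner triple system on $t$ points has Tur\'an density exactly
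$$\frac{(t-2)(t-3)}{(t-1)^2}.$$
In particular, we determine the Tur\'an densities of the geometries $PG(k,2)$ and $AG(k,3)$ for all large $k$. We also obtain a sharp bound on the $p$-spectral radius of a hypergraph with $m$ edges that omits such a system.
\end{abstract}

\textsl{keywords:} Lagrangian, $p$-spectral radius, Tur\'an density, Steiner triple system, Motzkin--Straus theorem

\section{History}
Let $H$ be an $r$-uniform hypergraph, or $r$-graph. For $p\geq1$, its {\em $p$-spectral radius} \cite{KLM,Nik} is
$$\rho_p(H)=\max\Big\{r\sum_{e\in E(H)}\prod_{v\in e}x_v\colon\ {\bf x}\geq0,\ \|{\bf x}\|_p=1\Big\},$$
and its {\em Lagrangian} is $\mu(H)=\rho_1(H)/r$. We call $H$ {\em $F$-free} if it has no subgraph isomorphic to $F$. The {\em Tur\'an number} ${\rm ex}(N,F)$ is the largest number of edges in an $F$-free $r$-graph on $N$ vertices. The {\em Tur\'an density} is $\pi(F)=\lim_{N\to\infty}{\rm ex}(N,F)/{N\choose r}$.

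By the theorem of Motzkin and Straus \cite{MS}, a graph whose Lagrangian exceeds that of $K_{t-1}$ contains every graph on $t$ vertices. A basic question is what the inequality
\begin{equation}\label{eq:MS}
\mu(H)>\mu(K_{t-1}^r)
\end{equation}
implies when $r\geq3$.

One line of work concerns the number of edges. It begins with a conjecture of Frankl and F\"uredi \cite{FF}, which arose from a Tur\'an problem. After results of Talbot \cite{Tal}, Tyomkyn \cite{Tyo} and others, Lu \cite{Lu} proved that $\rho_p(H)\leq rm/s^{r/p}$ when $H$ has $m={s\choose r}$ edges. Hence \eqref{eq:MS} forces more than ${t-1\choose r}$ edges. Gruslys, Letzter and Morrison \cite{GLM} disproved the full Frankl--F\"uredi conjecture for $r\geq4$, and proved it for $r=3$ and large $m$.

For Tur\'an problems one needs to know which subgraphs are forced. An $r$-graph $F$ on $t$ vertices is called {\em perfect}, or $\lambda$-perfect, if \eqref{eq:MS} implies $F\subseteq H$. Sidorenko \cite{Sid} found an infinite family of perfect hypergraphs, built from trees. Hefetz and Keevash \cite{HK} and Jiang, Peng and Wu \cite{JPW} showed that $3$-uniform matchings are perfect. Yan and Peng \cite{YP} did the same for the linear triangle. A hypergraph is {\em linear} if any two of its edges share at most one vertex.

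\begin{conjecture}\cite{YP}\label{c1}
For each $r\geq3$, every linear $r$-graph with sufficiently many vertices is perfect.
\end{conjecture}

The densest linear $3$-graphs are the {\em Steiner triple systems}, in which each pair lies in exactly one edge. The smallest nontrivial one is the Fano plane. De Caen and F\"uredi \cite{dCF} proved that its Tur\'an density is $3/4$, so it is not perfect. Its Tur\'an number was found for large $N$ in \cite{FS,KS}. We know of no larger Steiner triple system whose Tur\'an density has been determined. For the projective geometry $PG(k,2)$, which has $t=2^{k+1}-1$ points, Keevash \cite{Kee} placed $1-\pi$ between the orders $t^{-2}$ and $t^{-1}$.

We prove Conjecture \ref{c1} for $r=3$.

\begin{theorem}\label{t1}
There is a constant $t_0$ with the following property. If $F$ is a linear $3$-graph on $t\geq t_0$ vertices and $H$ is an $F$-free $3$-graph, then
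$$\mu(H)\leq\mu(K_{t-1}^3)=\frac{(t-2)(t-3)}{6(t-1)^2}.$$
Equality holds exactly when $H$ contains $K_{t-1}^3$.
\end{theorem}

This solves the Tur\'an density problem for all large Steiner triple systems. The answer depends only on the number of points.

\begin{theorem}\label{t2}
Let $F$ be a Steiner triple system on $t\geq t_0$ points. Then
$$\pi(F)=\frac{(t-2)(t-3)}{(t-1)^2}\qquad\mbox{and}\qquad
{\rm ex}(N,F)\leq{t-1\choose3}\Big(\frac N{t-1}\Big)^3,$$
with equality whenever $t-1$ divides $N$. Moreover, for every $p\geq1$, every $F$-free $3$-graph $H$ with $m$ edges satisfies
\begin{equation}\label{eq:p}
\rho_p(H)\leq\Big(\frac{(t-2)(t-3)}{2(t-1)^2}\Big)^{1/p}(3m)^{1-1/p}.
\end{equation}
The complete $(t-1)$-partite $3$-graphs with equal parts attain this bound.
\end{theorem}

We do not compute $t_0$, and we leave Conjecture \ref{c1} open for $r\geq4$.

Our method is probabilistic. We sample vertices from an optimal weighting of $H$ and embed $F$ in the sample. The main outside tool is a theorem of Delcourt and Postle \cite{DP} on conflict-free matchings; see also \cite{GJKKL}. It needs small codegrees and some spare vertices. Our sample may have neither, and most of the work goes into removing these two requirements. Section 2 contains the embedding lemmas. Section 3 contains the proofs of the theorems.

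\section{Lemmas on embeddings}
Throughout, $F$ is a linear $3$-graph on $t$ vertices, and $t$ is large in terms of all constants. We call the vertices and edges of $F$ {\em points} and {\em lines}. For a set $B$ of triples, $d_B(w)$ and $d_B(w,w')$ denote degrees and codegrees, with $d_B(w,w)=0$. We write {\em whp} for ``with probability $1-o(1)$''. We use the inequalities of Chernoff and McDiarmid and the Lov\'asz local lemma freely.

The next statement is a special case of the small-codegree bipartite theorem of \cite{DP}. The conditions there on $2$-codegrees and common $2$-degrees follow from our bound on conflicts of size two.

\begin{theorem}[Delcourt--Postle \cite{DP}]\label{DP}
There is $\alpha>0$ such that the following holds for all large $D$. Consider a bipartite multigraph with parts $A,A'$ and multiplicities at most $D^{4/5}$. Suppose that degrees are at least $(1+D^{-\alpha})D$ in $A$ and at most $D$ in $A'$. Let some matchings of size two or three be designated as conflicts. Suppose that each edge is in at most $\alpha D^2\log D$ conflicts of size three and at most $D^{4/5}$ of size two, and that any two edges are in at most $D^{4/5}$ conflicts of size three. Then some matching covers $A$ and contains no conflict.
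\end{theorem}

We need a weighted form. We derive it by repeated halving, a standard device used for instance in \cite{Alon,LS}.

\begin{lemma}\label{l1}
For $0<\eta\leq1\leq C$ there is $\theta>0$ such that the following holds. Consider a bipartite graph with parts $A,A'$, edge weights $0\leq\omega(e)\leq\theta$, and conflicts of size two or three. Suppose that the weights sum to at least $1+\eta$ at each vertex of $A$, and to at most $1$ at each vertex of $A'$. Suppose also that, with all sums taken over conflicts,
\begin{align*}
\sum_{\{e,f,g\}}\omega(f)\omega(g)\leq C\quad\mbox{and}\quad\sum_{\{e,f\}}\omega(f)&\leq\theta&&\mbox{for each edge }e,\\
\sum_{\{e,f,g\}}\omega(g)&\leq\theta&&\mbox{for all edges }e\neq f.
\end{align*}
Then some matching covers $A$ and contains no conflict.
\end{lemma}

We call these three sums the {\em $3$-degree}, the {\em $2$-degree} and the {\em codegree}.

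\begin{proof}
Ignore conflicts that are not matchings. Scale down so that the sums at $A$ equal $1+\eta$. Take $D$ large and $\theta=D^{-1/4}$. For a very large $N=2^kD$, replace each edge $e$ by $\lfloor N\omega(e)\rfloor$ copies of weight $1/N$, and copy the conflicts accordingly. The sums at $A$ are still at least $1+\eta/2$.

Keep each edge independently with probability $1/2$ and double its weight. This preserves the expected values of the vertex sums, the weights of the parallel classes, and the three conflict sums. Each of these changes by more than $N^{-1/4}$ with probability $e^{-\Omega(\sqrt N)}$. For a $3$-degree this follows from McDiarmid's inequality, since each edge has effect at most $4/N$ and the effects sum to $O(C)$. Each nontrivial event involves $O(N^2)$ edges, and each edge is involved in $O(N^2)$ events. By the local lemma we can avoid them all.

Repeat until the weights are $1/D$. Each quantity has changed by at most $6D^{-1/4}$ in total. Now Theorem \ref{DP} applies with $D+6D^{3/4}$ in place of $D$.
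\end{proof}

Our first embedding lemma needs spare vertices. It allows a pair to lie in a positive proportion of non-edges.

\begin{lemma}\label{l2}
Fix $0<\eta\leq1\leq C$. Let $G$ be a $3$-graph with between $(1+\eta)t$ and $Ct$ vertices. Suppose that every vertex lies in at most $Ct$ non-edges, and every pair lies in at least $\eta t$ edges. Then $F\subseteq G$.
\end{lemma}

\begin{proof}
Let $B$ be the set of non-edges and put $b(w,w')=d_B(w,w')/t$. Thus $\sum_{w'}b(w,w')\leq2C$. Let $10\theta$ be the constant given by Lemma \ref{l1} for $\eta/4$ and $100C/\eta$. Put
$$L=\log t,\qquad\rho=L^{-20},\qquad\delta=L^{-100},\qquad D=\lceil L^{2/3}\rceil.$$
We first embed a few points. We then give the other points lists of vertices, so that a pair with $b\geq\theta$ can appear on a line only if the third point is already embedded and completes an edge.

\step{Step 1: a reserve.}
Put each vertex in a set $R_0$ independently with probability $\rho$. A vertex $w$ has at most $2CL^{10}$ partners $w'$ with $b(w,w')>L^{-10}$. So whp only $o(t)$ vertices have such a partner in $R_0$, and only $o(\rho t)$ of these lie in $R_0$. Delete the latter from $R_0$ to get $R$.

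Let $\hat b(w,w')$ be the proportion of $z\in R$ with $ww'z\in B$. By Chernoff's inequality we may fix $R$ so that $\rho t\leq|R|=o(t)$, every pair forms an edge with at least $\eta|R|/(2C)$ members of $R$, and $\hat b\leq2b+t^{-1/2}$. Counting non-edges gives
$$\sum_{w'}\hat b(w,w')\leq2C/\rho,\qquad\sum_{\{w,w'\}}\hat b(w,w')\leq Ct.$$
Hence there is a set $W$ of $\lceil(1+\eta/2)t\rceil$ vertices outside $R$ such that
\begin{equation}\label{eq:W}
\sum_{w'}\hat b(w,w')\leq\frac{8C}\eta\quad(w\in W),\qquad b(z,w)\leq L^{-10}\quad(z\in R,\ w\in R\cup W).
\end{equation}
Let $\Gamma$ be the graph of pairs in $W$ with $b\geq\theta$. Its degrees are at most the constant $d=\lceil2C/\theta\rceil$.

\step{Step 2: labels.}
Color each pair of points that lies on a line by the third point of that line. Color the other pairs properly with at most $t$ new colors. This gives a proper edge-coloring $\chi$ of the complete graph on the points.

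Independently with probability $\delta$, give each color a uniformly random {\em label} in $R$. For $e\in\Gamma$, a color is {\em $e$-good} if it has a label that forms an edge of $G$ with $e$. This has probability $a_e\geq\delta\eta/(2C)$. A labelled point is {\em faulty} if another point has the same label, or if it lies on a line whose three labels form a member of $B$. Whp the following hold.
\begin{enumerate}
\item[(L1)] Let $k\leq dD$, let $u_1,\dots,u_k$ be distinct points, and let $e_1,\dots,e_k\in\Gamma$. The number of points $v$ such that each $\chi(vu_i)$ is $e_i$-good is $t\prod_ia_{e_i}+O(t^{2/3})$.
\item[(L2)] At most $2\delta t$ points are labelled, and at most $\delta tL^{-79}$ are faulty.
\item[(L3)] For each point $v$, the sum of $\hat b(z,z')$ over the lines through $v$ whose other points have labels $z,z'$ is at most $1/10$.
\end{enumerate}
Indeed, one color changes the count in (L1) by at most $k$. So McDiarmid's inequality applies, and there are only $e^{O(L^2)}$ choices. A labelled point is faulty with probability $O(\delta/\rho+\delta^2/\rho^2)$, which gives (L2). The sum in (L3) has mean $O(\delta^2/\rho^2)$ and independent terms of size at most $3L^{-10}$.

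Fix such labels. Note that $\prod_ia_{e_i}=t^{-o(1)}$ in (L1). Let $V_0$ be the set of labelled points that are not faulty, and map each of them to its label.

\step{Step 3: slots.}
Give each $w\in W$ a set of $D$ {\em slots}, and write $w_s$ for the vertex of a slot $s$. Slots $s,s'$ are {\em adjacent} if $w_sw_{s'}\in\Gamma$. They are {\em near} if $w_s,w_{s'}$ are at distance at most two in $\Gamma$. Color the square of $\Gamma$ properly with $d^2+1$ colors, and order the slots by the colors of their vertices.

We assign a point $X_s$ to each slot in turn, uniformly among the points that obey two rules:
\begin{itemize}
\item near slots receive distinct points;
\item if $s,s'$ are adjacent, then $\chi(X_sX_{s'})$ is $w_sw_{s'}$-good.
\end{itemize}
The slots adjacent to $s$ are near one another. So by (L1), the number of choices for $X_s$ is $(1\pm t^{-1/4})t\prod a_{w_sw_{s'}}=t^{1-o(1)}$, where the product is over earlier adjacent slots.

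\step{Claim a:} {\em The slots of a set $S$ with $|S|\leq L^3$ take any prescribed points with probability at most $2t^{-|S|}\prod a_{w_sw_{s'}}^{-1}$. Here the product is over adjacent pairs in $S$. For a single slot the probability is $(1+o(1))/t$.}

\smallskip
Close $S$ under taking earlier near slots. The resulting set $S'$ lies within distance $2d^2$ of $S$, so $|S'|=O(L^4)$. Each assignment on $S'$ that obeys the rules has probability $(1+o(1))t^{-|S'|}\prod a^{-1}$, with the product over adjacent pairs in $S'$. If the prescribed points break a rule, the probability is zero. Otherwise we count their extensions to $S'$ one slot at a time by (L1). There are $(1+o(1))t^{|S'|-|S|}\prod a$ of them, with the product over the adjacent pairs of $S'$ not contained in $S$. This proves the claim.

\smallskip
A {\em pattern} is a set $T$ of at most three pairwise non-adjacent slots, with a prescribed point for each. It {\em occurs} if the slots take these points. Two patterns are {\em linked} if they share a slot or contain adjacent slots. The next claim uses a standard moment argument; see \cite{JR}.

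\step{Claim b:} {\em Give a family of patterns nonnegative weights $\omega$ with $\sum\omega(T)t^{-|T|}\leq h$, and let $k\leq L^2$. With probability at least $1-2^{1-k}$, the following holds. If a set of occurring patterns has each member linked to members of total weight at most $\Delta$, then its total weight is at most $2h+k\Delta$. The family may depend on $X_{s_0}$, for one slot $s_0$ that is neither equal nor adjacent to any slot of a pattern.}

\smallskip
Consider the ordered $k$-tuples of pairwise unlinked occurring patterns, and sum the products of their weights. By Claim a the sum has mean at most $2h^k$. A set violating the conclusion makes the sum exceed $(2h)^k$. So the claim follows from Markov's inequality.

\step{Step 4: cleaning.}
A {\em clash} is a triple of pairwise non-adjacent slots whose points form a line and whose vertices form a member of $B$. Let $\Gamma'$ be the graph of pairs with $b\geq t^{-1/10}$. A slot $s$ is {\em bad} in each of the following cases.
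\begin{enumerate}
\item[(B1)] For some adjacent $s'$, the color $\chi(X_sX_{s'})$ is a faulty point.
\item[(B2)] Together with two points of $V_0$, or with one such point and another slot, $s$ places a member of $B$ on a line.
\item[(B3)] For some $s'$, at least $10D\max\{b(w_s,w_{s'}),D^{-1/2}\}$ clashes contain $s$ and $s'$.
\item[(B4)] More than $23CD^2$ clashes contain $s$.
\item[(B5)] The slot $s$ is in one of two distinct linked pairs of slots, such that both pairs of vertices are in $\Gamma'$ and both pairs of points have the same color.
\end{enumerate}
We show that the expected number of bad slots is $O(tL^{-77})$. By Claim a and (L2), case (B1) contributes $O(tD^2L^{-79})$. In (B2) the two slots cannot be adjacent, by the second rule. Each label is in at most $Ct$ members of $B$, so this case contributes $O(|V_0|D^2)$.

For (B3), fix non-adjacent $s,s'$. Write $b=b(w_s,w_{s'})$, and let $k$ be the threshold rounded up. Slots at the same point are non-adjacent. So by Claim a the probability is at most
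$$2(bD)^k/k!\leq bD\,2^{-\sqrt D}.$$
The sum over all $s,s'$ is $O(tD^32^{-\sqrt D})$.

Suppose that (B3) does not hold for $s$. Then at most $20CD^2$ clashes contain $s$ and some $s'$ with $b(w_s,w_{s'})\geq D^{-1/2}$. View the other clashes through $s$ as patterns of two slots and weight one. Apply Claim b with $s_0=s$, $h=CD^2$, $\Delta=O(D^{3/2})$ and $k=\lceil D^{1/3}\rceil$. It shows that (B4) holds without (B3) with probability at most $2^{1-k}$.

In (B5) there are $t^{6/5+o(1)}$ choices of slots. For each choice, the point of one slot is determined by those of earlier slots. So this case contributes $t^{1/5+o(1)}$.

Next consider the number of slots at a given point. Their vertices are distinct, and their number has mean $(1+\eta/2+o(1))D$. The points assigned to the slots of $w$ depend only on the random choices within distance $2d^2$ of $w$. So $W$ splits into a bounded number of classes, each consisting of vertices with independent outcomes. By Chernoff's inequality in each class, the number lies in $[(1+\eta/4)D,3D]$ with probability $1-e^{-\Omega(D)}$.

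Let $Y$ consist of the faulty points, and of the unlabelled points that have a bad slot or a number of slots outside this interval. Whp $|Y|\leq tL^{-70}$. A slot is {\em live} if its point is outside $V_0\cup Y$. If two adjacent live slots lie on a line, then its third point is in $V_0$.

\step{Step 5: lists for $Y$.}
For $v\in Y$, we study what happens if $v$ is mapped to a uniformly random $z\in R$. We say that two slots or labels on a line through $v$ {\em block} $z$ if their vertices form a member of $B$ with $z$. Whp, the following averages over $z$ hold for all $v\in Y$.
\begin{enumerate}
\item[(i)] At most $6CD^2$ pairs of live slots block $z$.
\item[(ii)] At most $1/10$ triples of live slots $s,s',s''$ have both $ss'$ and $ss''$ blocking $z$.
\item[(iii)] At most $1/10$ pairs of a live slot and a point of $V_0$ block $z$.
\end{enumerate}
In each case we apply Claim b with $k=D^2$, which permits a union bound over all points $v$. The weight of a pattern is the proportion of $z\in R$ for which it is counted. Each point carries at most $3D$ live slots, so an occurring pattern of live slots is linked to $O(D^3)$ others.

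In (i) we take $h=CD^2$ and treat the pairs in $\Gamma'$ separately. For these, (B5) allows $\Delta=1$. For the other pairs we may take $\Delta=t^{-1/11}$.

In (ii), one of the two pairs is outside $\Gamma'$ by (B5), so again $\Delta=t^{-1/11}$. By \eqref{eq:W},
$$\sum\omega(T)t^{-|T|}\leq D^3\max_{z\in R}\sum_{w\in W}b(z,w)^2\leq2CD^3L^{-10}=o(1).$$

In (iii) the patterns are single slots of weight at most $3L^{-10}$. We may take $\Delta=O(DL^{-10})$ and $h=O(\delta D/\rho)$. This proves (i)--(iii). Fix an outcome in which they hold and $|Y|\leq tL^{-70}$.

The {\em options} of a point outside $Y$ are its label if it is in $V_0$, and the vertices of its slots otherwise. Let $g_v(z)$ be the sum of $\hat b(z,w)$ over all lines $vv'u$ with $v'\in Y$, $u\notin Y$, and all options $w$ of $u$. Its average over $z\in R$ is at most $3D|Y|\cdot2C/(\rho^2t)=o(1/L)$.

Let $R_v$ be the set of $z\in R$ with the following properties: $z$ is not the label of a point; it is not blocked by a pair involving $V_0$; it has no triple as in (ii); it is blocked by at most $60CD^2$ pairs of live slots; and $g_v(z)\leq1/L$. By (L3), (i)--(iii) and Markov's inequality, $|R_v|\geq|R|/2$.

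\step{Step 6: the matching.}
We apply Lemma \ref{l1} with $A=V(F)\setminus V_0$ and $A'=W\cup R$. Each live slot $s$ gives a {\em main} edge $(X_s,w_s)$ of weight $1/D$. Each $v\in Y$ and $z\in R_v$ give a {\em reserve} edge $(v,z)$ of weight $2/|R_v|\leq4/|R|$. The conditions on vertex sums hold with $\eta/4$.

Three edges that place a member of $B$ on a line form a conflict, unless exactly two of them are reserve edges. Two reserve edges $(v,z),(v',z')$ form a conflict if there is a line $vv'u$ with $u\notin Y$ and an option $w$ of $u$ with $zz'w\in B$.

The $2$-degrees are at most $4/L$. A main edge has $3$-degree at most $23C+32C/\eta$, by (B4) and \eqref{eq:W}. A reserve edge has $3$-degree at most $60C+O(|Y|t/|R|^2)\leq61C$. Two main edges have codegree at most $10\theta$: use (B3) if the third point is outside $Y$, and $4\hat b\leq9\theta$ if it is in $Y$. A main edge and a reserve edge have codegree at most $1/D$. Two reserve edges have codegree $O(L^{-10})$.

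So there is a conflict-free matching covering $A$. Together with the labels of $V_0$ it defines an injection from $V(F)$ to $V(G)$. Lines that miss $V_0$, or contain two points of $Y$, go to edges by the choice of conflicts. The other lines go to edges by (B2) and the definitions of $V_0$ and $R_v$.
\end{proof}

For an exact result we must also embed $F$ when there are almost no spare vertices. We use the local lemma for random injections in the following form.

\begin{theorem}[Lu--Sz\'ekely \cite{LSz}]\label{LLL}
Consider events for a uniformly random bijection between two finite sets, each prescribing the images of at most three elements. Suppose that, for every element of either set, the events involving it have total probability at most $1/24$. Then some bijection avoids all the events.
\end{theorem}

A {\em marking} of a $3$-graph consists of a set of vertices called {\em hubs}, and disjoint pairs of other vertices called {\em couples}. Each couple has a designated hub with which it forms an edge. The three pairs inside such an edge are {\em marked}. A {\em defect} is a non-edge that contains no marked pair. A marked pair may lie in just one edge.

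\begin{lemma}\label{l3}
For $0<\eta,\xi\leq1\leq M$ there is $\gamma>0$ such that the following holds. Let $G$ have a marking with at most $M$ hubs and $j\leq\gamma t$ couples. Let $B$ be the set of defects, and suppose that $|B|\leq\gamma t^2$. Suppose that every unmarked pair lies in at least $\eta t$ edges, and that $d_B(w,w')\leq t/4$ whenever $w,w'$ are in different couples. If
$$|V(G)|>t-1+\xi\,(|B|/t+j+1),$$
then $F\subseteq G$.
\end{lemma}

\begin{proof}
Put $m=|B|/t+j+1\leq3\gamma t$, $c=10^{-3}$, $\eta_0=\min\{c,\eta/4\}$ and $C=20/\xi$. Implied constants do not depend on $\gamma$. We will discard at most $\xi m$ vertices, so at least $t$ will remain.

First discard the non-hubs with $d_B>Ct$, together with their partners in couples. This removes at most $0.3\xi m$ vertices. The {\em units} are the remaining couples, and the other remaining non-hubs with $d_B>ct$ as singletons. They contain at most $3m/c$ vertices. Let $N$ be the set of remaining vertices outside the hubs and units. Then $|N|\geq0.9t$, and every unmarked pair forms edges with at least $\eta t/2$ members of $N$.

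We may add lines to $F$ until it is maximal. The uncovered pairs then form a triangle-free graph, so $F$ has at least $t^2/13$ lines. Hence at least $t/5$ points have degree at least $t/8$.

\step{Step 1: placing the units.}
Place each hub independently at a uniformly random point of degree at least $t/8$. Then give each unit $D$ independent random {\em placements}, for a constant $D$ chosen below. A singleton is placed at a uniformly random point. A couple is placed, in random order, at the other two points of a uniformly random line through its hub. Given the hubs, a vertex of a placement lands at any given point with probability at most $4/t$. We regard each hub as having one placement.

A {\em clash} is a triple of placements that puts a defect on a line. For a pair $\pi$ of placements of different units or hubs, let its {\em weight} $\beta(\pi)$ be the sum of $d_B(w,w')/t$ over the pairs $ww'$ with one vertex from each. Then $\sum_\pi\beta(\pi)=O(m)$. We ignore pairs of weight zero, which include each couple with its own hub. We say that $\pi$ {\em hits} $v$ if some line contains $v$ and a further point from each of the two placements.

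Two distinct pairs hit a common point with probability $O(1/t)$. To see this, expose last a placement that lies in only one of the pairs, choosing a non-hub if possible. If it has to be a hub, then no placement in either pair depends on it.

Call a placement {\em clean} if it shares no point with another placement. Call $\pi$ {\em bad} if it hits a point that is also hit by other pairs of clean placements, each of weight at most $\beta=\beta(\pi)$, with total weight above $\eta_0$. We claim that
\begin{equation}\label{eq:bad}
\PP(\pi\mbox{ is bad})=O(\min\{\gamma,\sqrt\gamma\,\beta\}).
\end{equation}
The bound $O(\gamma)$ follows from Markov's inequality. It suffices unless $(M+4)\beta\leq\eta_0/2$. In that case, condition on the hubs and on $\pi$, and fix one of the at most four points $v$ that $\pi$ hits. Among the competing pairs at $v$, at most $M+4$ involve a hub or a member of $\pi$. Each placement is in at most two of the rest. So if $\pi$ is bad at $v$, some family of disjoint pairs hitting $v$ has weight above $\eta_0/6$.

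Disjoint pairs hit $v$ independently, each with probability at most $16/t$. Sum $\prod_{\pi'}(e^{\beta(\pi')/\beta}-1)$ over all families of disjoint pairs of weight at most $\beta$ that hit $v$ and avoid the hubs and $\pi$. This sum has mean at most $e^{O(\gamma)/\beta}$. If $\pi$ is bad at $v$, it exceeds $e^{\eta_0/(6\beta)}$. So $\pi$ is bad with probability at most $4e^{-\eta_0/(7\beta)}$. The geometric mean of the two bounds gives \eqref{eq:bad}.

We discard a unit in each of the following cases.
\begin{enumerate}
\item[(a)] One of its placements is not clean, or is in a clash with a hub.
\item[(b)] A point of one of its placements is hit by a pair of weight above $\eta_0$ that does not contain this placement.
\item[(c)] One of its placements is in a bad pair.
\item[(d)] More than half of its placements are each in more than $C'D^2$ clashes without hubs.
\end{enumerate}
Cases (a) and (b) have probability $O(\gamma)$ for each unit. By \eqref{eq:bad} there are $O(\sqrt\gamma\,m)$ bad pairs on average. A placement is in at most $8CD^2$ clashes without hubs on average, so (d) has probability at most $16C/C'$. Choose $C'$ large, depending on $\xi$. Then there is an outcome in which we discard at most $0.1\xi m$ vertices, the hubs are at distinct points with no three on a line, and no pair of hubs is bad.

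Apply Lemma \ref{l1} with the remaining units as $A$. Each placement in at most $C'D^2$ clashes is an edge of weight $4/D$ leading to its own vertex of $A'$. The clashes are the conflicts. The $3$-degrees are at most $16C'$ and the codegrees are at most $16/D$. So if $D$ is large in terms of $C'$, we can select one placement per unit with no clash.

This is a partial embedding. Each marked pair in it lies on a fully occupied line. At every point, the selected pairs hitting it, apart from the heaviest one, have total weight at most $\eta_0$.

\step{Step 2: exceptional points.}
A point not occupied by a hub is {\em exceptional} if it is hit by a selected pair of weight above $\eta_0$. There are $O(m)$ such points, and they are unoccupied by (b). Let $v$ be one of them. Its heaviest pair occupies either one line through $v$, or two lines if it consists of two couples. In the first case at least $\eta t/2$ members of $N$ complete an edge on this line. In the second case at least $|N|-t/2$ members complete edges on both lines. Allowing for the other pairs, at least $\eta t/4$ members of $N$ can be put at $v$ without creating a defect. Choose one uniformly at random, independently for each exceptional point.

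Call a pair of occupied points {\em new} if at least one of them is exceptional. Its weight is $d_B(w,w')/t\leq c$, where $w,w'$ are its vertices. It hits the third point of its line. The weights of the new pairs hitting a given point are independent, and their sum has mean $O(|B|/t^2)=O(\gamma)$. Call a new pair of weight $\beta$ {\em bad} if the other new pairs hitting the same point with weight at most $\beta$ have total weight above $c$. Given $\beta$, an exponential moment bounds this probability by $e^{(O(\gamma)-c)/\beta}=O(\beta)$.

An exceptional point is {\em troubled} if it shares its vertex with another point, lies on a line carrying a defect, or is in a bad new pair. Each of these events has probability $O(\gamma)$. For the second, the line must contain another exceptional point, and the probability is $O(|B|/t^2+m|B|/t^3)$. For the third, the new pairs containing the point have expected total weight $O(\gamma)$.

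Fix an outcome with at most $0.1\xi m$ troubled points, none of which has a pair of hubs as its heaviest pair. Vacate each troubled point, and discard a unit from its heaviest pair. We have discarded at most $\xi m$ vertices in all. Every unoccupied point is now hit by old and new pairs of total weight at most $4c$.

\step{Step 3: completion.}
At least $0.9t$ points are unoccupied. Map them by a random bijection to equally many unused members of $N$. The events to avoid are the assignments that put a defect on a line.

A member of $N$ lies in at most $ct$ defects, and each contributes probability at most $2/t$. For a point, the lines with two occupied points contribute at most $5c$. The other lines contribute $O(|B|/t^2)=O(\gamma)$. So Theorem \ref{LLL} gives a map with no defect on a line. Each marked pair in the image lies on the line of its marked edge. Hence every line goes to an edge of $G$.
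\end{proof}

\section{Proof of Theorem \ref{t1} and Theorem \ref{t2}}
\begin{proof}[Proof of Theorem \ref{t1}]
Put $n=t-1$. Let $H$ be $F$-free with $\mu(H)\geq\mu(K_n^3)$. Take an optimal vector ${\bf x}$ with smallest support, and restrict $H$ to this support. By a lemma of Frankl and R\"odl \cite{FR}, every pair now lies in an edge. If at most $n$ vertices remain, Maclaurin's inequality shows that they span $K_n^3$ and that $\mu(H)=\mu(K_n^3)$. So we assume that $|V(H)|\geq t$ and derive a contradiction.

Fix $\xi=10^{-7}$, a large absolute constant $M$, and $\eta=1/(1000M)$. Let $\gamma\leq\eta/100$ be given by Lemma \ref{l3} for $\eta/30$, $\xi$ and $M$. Let $\zeta>0$ be small in terms of $\gamma$.

Let $X,X',X''$ be independent random vertices with distribution ${\bf x}$. A triple with a repeated vertex counts as a non-edge. The first-order conditions at ${\bf x}$ give, for every vertex $v$,
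\begin{equation}\label{eq:eps}
\PP(vXX'\notin H)=\varepsilon:=1-6\mu(H)\leq\frac3n-\frac2{n^2}.
\end{equation}
Put $q(u,v)=\PP(uvX\in H)$. The second-order conditions give $\sum_{u,v}y_uy_vq(u,v)\leq0$ whenever $\sum_uy_u=0$. Take ${\bf y}$ with entries $q(u,w)^{-1/2}$ at $u$ and $q(v,w)^{-1/2}$ at $v$, and the balancing entry at $w$. This shows that $\sqrt q$ is a metric. The observation goes back to Schoenberg, and it is used for Lagrangians in \cite{LL}.

Write $N_\sigma(v)=\{u\colon q(u,v)<\sigma\}$ and $\kappa_\sigma=\PP(q(X,X')<\sigma)$. We call a pair {\em $\sigma$-close} if $q<\sigma$, and we write $x(S)$ for the weight of a set $S$. Let $\sigma\leq1/10$. By \eqref{eq:eps}, the weight $a=x(N_\sigma(v))$ satisfies $(1-\sigma)a\leq\varepsilon$ and $2(1-\sigma)a-a^2\leq\varepsilon$. Hence
\begin{equation}\label{eq:ball}
x(N_\sigma(v))\leq1.7/n.
\end{equation}
Inclusion--exclusion now gives
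\begin{equation}\label{eq:close}
\PP(XX'X''\notin H\mbox{ and it has a $\sigma$-close pair})\geq3(1-\sigma)\kappa_\sigma-9/n^2.
\end{equation}

\step{Claim c:} $\kappa_\zeta>(1-\zeta)/n$.

\smallskip
Suppose not. Make $k=\lceil Kt\rceil$ independent draws from ${\bf x}$, where $K$ is large in terms of $\zeta$. Let $I$ be the set of draws that are not $\zeta$-close to an earlier draw. By convexity,
$$\E|I|\geq\sum_{i=0}^{k-1}(1-\kappa_\zeta)^i\geq(1+\zeta/2)t.$$
So $|I|\geq(1+\zeta/4)t$ with probability at least $\zeta/(5K)$.

Choose $\nu$ small and then $C$ large. Each of the following fails with probability less than $\zeta/(20K)$.
\begin{itemize}
\item At most $\zeta\nu t/8$ of the first $\lfloor\nu t\rfloor$ draws are outside $I$. The mean is at most $\nu^2t$.
\item At most $\zeta\nu t/8$ draws lie in more than $Ct$ non-edges among the draws. The mean number of non-edges is at most $K^3t^2$.
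\item Any two draws that are not $\zeta$-close form edges with at least $\zeta\nu t/2$ of the first $\lfloor\nu t\rfloor$ draws.
\end{itemize}
Take an outcome with all four properties, and delete from $I$ the draws in more than $Ct$ non-edges. The remaining draws are distinct vertices, and they satisfy the hypotheses of Lemma \ref{l2} with $\zeta\nu/4$ for $\eta$. So $F\subseteq H$, a contradiction. The claim is proved.

\step{The structure of $H$.}
By Claim c, \eqref{eq:eps} and \eqref{eq:close}, we have $\varepsilon\geq(3-7\zeta)/n$ and $\kappa_\zeta\leq(1+2\zeta)/n$. We also have
\begin{equation}\label{eq:soft}
\PP(XX'X''\notin H\mbox{ and it has no $\zeta$-close pair})\leq7\zeta/n.
\end{equation}
The left side of \eqref{eq:soft} is at least $0.9(\kappa_{36\eta}-\kappa_\zeta)$ by \eqref{eq:ball}. So $\kappa_{36\eta}\leq(1+10\zeta)/n$.

Call $v$ {\em heavy} if $x(N_\eta(v))\geq0.9/n$. Take a maximal family of heavy vertices $c_1,\dots,c_{n_1}$ with disjoint sets $N_\eta(c_i)$. Define the $i$-th {\em core} to be $N_{4\eta}(c_i)$ and the $i$-th {\em cell} to be $N_{9\eta}(c_i)$. Every heavy vertex lies in a core. The $c_i$ are at distance at least $7\sqrt\eta$ from one another, since otherwise \eqref{eq:ball} fails for $\sigma=64\eta$. Cores and cells have weights between $0.9/n$ and $1.7/n$.

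Let $Y$ be the set of vertices outside all cells, and put $y=x(Y)$. Two vertices are {\em tied} if they are $\eta$-close or lie in the same cell. Tied pairs are $36\eta$-close. Vertices of different cells are not tied, and no vertex of $Y$ is tied to a vertex of a core. A non-edge is {\em loose} if it has no tied pair. Put
\begin{align*}
s&=n^2\,\PP(XX'X''\mbox{ is loose})\leq7\zeta n,\\
\ell&=n^2\,\PP(XX'X''\in H,\mbox{ and some cell contains $X,X'$ but not $X''$}).
\end{align*}

Suppose that $v$ is not heavy. Then, with probability at least $\varepsilon-1.8/n-\kappa_{36\eta}\geq0.18/n$, the triple $vXX'$ is a non-edge in which $v$ is $\eta$-close to neither vertex and $X,X'$ are not tied. By \eqref{eq:soft}, the vertices outside the cores therefore have weight at most $40\zeta$. For $v\in Y$ such a triple is loose, so
\begin{equation}\label{eq:y}
0.18\,ny\leq s.
\end{equation}
The cells $K$ satisfy $\sum_Kx(K)^2\leq\kappa_{36\eta}$. So the Cauchy--Schwarz inequality gives $n_1\geq(1-100\zeta)n$.

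We need a sharper bound on $n_1$. Let $\kappa$ be the probability that $X,X'$ are in $Y$ and tied. Count separately the non-edges with exactly two vertices in one cell, those with a tied pair in $Y$, and the loose ones. This gives
$$\varepsilon\geq3\sum_K\big(x(K)^2-x(K)^3\big)-\frac{3\ell}{n^2}+3(1-\eta)\kappa-\frac{3y}{n^2}+\frac s{n^2}.$$
For $u=nx(K)$ we have $u^2-u^3/n\geq(2u-1)-(3u-2)/n$. Sum this over the cells, using $\sum u=n(1-y)$, and apply \eqref{eq:eps}. We get
\begin{equation}\label{eq:n1}
n_1\geq n-\tfrac13-200\zeta-2ny+(1-\eta)n^2\kappa+s/3-\ell.
\end{equation}

\step{The sample.}
Make the following independent {\em draws}, each from ${\bf x}$ conditioned on the stated set:
\begin{itemize}
\item for each cell $K$, a vertex $a_K$ from its core and two vertices $b_K,b_K'$ from $K$;
\item a sequence of $10n$ {\em free} draws from $V(H)$;
\item vertices $z_1,\dots,z_M$ from $V(H)$.
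\end{itemize}
There are at most $15n$ draws, and a vertex $v$ is drawn at most $15nx_v$ times on average. Let $U_0$ consist of all $a_K$, and of the free draws in $Y$ that are not tied to an earlier free draw in $Y$. No two members of $U_0$ are tied.

For $v\in Y$ put $\delta_v=n\,x(N_\eta(v)\cap Y)\in(0,0.9)$. Then $n^2\kappa=n\sum_{v\in Y}x_v\delta_v$, and
$$\E|U_0|\geq n_1+n\sum_{v\in Y}x_v\frac{1-e^{-10\delta_v}}{\delta_v}.$$
We have $(1-e^{-10\delta})/\delta+(1-\eta)\delta\geq1.97$ on $(0,0.9)$. Indeed, the first term is at least $0.98/\delta$ for $\delta\geq0.4$, and it exceeds $2$ for smaller $\delta$. With \eqref{eq:y} and \eqref{eq:n1} we obtain
\begin{equation}\label{eq:U0}
\E|U_0|\geq n-0.34+s/6-\ell.
\end{equation}

Let $e$ be the number of loose triples among all the draws. Then $\E e\leq600sn=O(\zeta n^2)$. Given one triple of draws, \eqref{eq:eps} shows that on average $O(n)$ loose triples share a draw with it. Hence ${\rm Var}(e)=O(n\,\E e)$. Call the outcome {\em regular} if
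\begin{itemize}
\item $e\leq\gamma t^2$;
\item any two draws with $q\geq\eta/9$ form edges with at least $\eta t/20$ of the $a_K$;
\item any two draws with $q\geq0.99$ form non-edges with at most $t/4$ draws.
\end{itemize}
The last two conditions fail with probability $e^{-\Omega(n)}$. For the second we use that the cores carry all but $40\zeta$ of the weight. By Chebyshev's inequality, the outcome is irregular with probability $O(\zeta/(\gamma^2n))$. So irregular outcomes contribute only $O(\zeta/\gamma^2)$ to the expected size of any set of draws.

\step{Claim d:} $s\leq3$ {\em and} $\ell\leq0.004$.

\smallskip
Take as hubs those $z_i$ that are tied to no other $z_{i'}$. Form $U_1$ by adding the hubs to $U_0$ and deleting the members of $U_0$ tied to them. Every cell keeps one vertex, so $|U_1|\geq n_1$. A hub in a core only replaces some $a_K$. A draw $z_i$ is outside the cores with probability at most $40\zeta$, and it then removes at most $18$ vertices on average. So $\E|U_1|\geq\E|U_0|-720M\zeta$.

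Flag each cell independently with probability $10^{-4}$. Call the cell $K$, with centre $c$, {\em usable} if all of the following hold.
\begin{enumerate}
\item $K$ is flagged, and $q\geq0.99$ between each of $b_K,b_K'$ and each of $b_{K'},b_{K'}'$, for every other flagged cell $K'$.
\item No free draw lies in $N_{16\eta}(c)$.
\item Some $z_i\notin K$ forms an edge with $b_K,b_K'$. No other $z_{i'}$ forms an edge with them, lies in $N_{16\eta}(c)$, or is tied to $z_i$.
\end{enumerate}
Given $b_K$ and $b_K'$, these three events are independent. By \eqref{eq:eps}, every set $N_{0.99}(v)$ has weight at most $300/n$, so the first event has probability at least $10^{-4}/2$. By \eqref{eq:ball}, the second has probability at least $e^{-18}$. Since $q(b_K,b_K')<36\eta$, the third has probability at least
$$\tfrac12M\cdot\PP(b_Kb_K'X\in H,\ X\notin K\mid b_K,b_K').$$
The expectations of the last probability sum over $K$ to at least $\ell/1.7^2$. So for large $M$, the number $j$ of usable cells satisfies $\E j\geq200\ell$.

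Consider a regular outcome, and choose $j'=\min\{j,\lfloor\gamma t\rfloor\}$ usable cells. In each of them replace $a_K$ by the couple $b_K,b_K'$, with hub $z_i$. In the resulting set every tied pair is marked, so every defect is loose. The subgraph of $H$ on this set satisfies the structural hypotheses of Lemma \ref{l3}. It is $F$-free, so
$$|U_1|+j'\leq n+\xi(e/t+j'+1).$$
Since $|U_1|\geq(1-100\zeta)n$, this rules out $j'=\lfloor\gamma t\rfloor$. Hence $|U_1|+j/2\leq n+\xi(e/t+1)$. Taking expectations and using \eqref{eq:U0}, we get
$$(1/6-600\xi)s+99\ell\leq0.35.$$
The claim follows.

\step{The last vertex.}
We now have $\E|U_0|\geq n-0.344$ and $\E e\leq1800t$. On regular outcomes, Lemma \ref{l3} with the empty marking gives $|U_0|\leq n+\xi(e/t+1)$. So $\E\max\{|U_0|-n,0\}\leq0.005$, and therefore
\begin{equation}\label{eq:last}
\PP(|U_0|\geq n)\geq0.65.
\end{equation}

Suppose first that every vertex lies in $U_0$ with probability above $1/2$. Then no two distinct vertices are tied, and every weight exceeds $1/(30n)$. So $H$ has at most $(30n)^3s/(6n^2)\leq13500t$ non-edges. By \eqref{eq:ball}, every pair lies in at least $\eta n/1.7$ edges. Since $|V(H)|\geq t$, Lemma \ref{l3} gives $F\subseteq H$, a contradiction.

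So there is a vertex $v$ with $\PP(v\notin U_0)\geq1/2$. For each $u\neq v$, fix a vertex $z(u)$ with $uvz(u)\in H$. Let $e^+$ count the non-edges formed by $v$ and two draws. Let it also count, for each draw $u\neq v$ in $N_{\eta/9}(v)$, the non-edges formed by $z(u)$ and two other draws. By \eqref{eq:eps} and \eqref{eq:ball}, $\E e^+\leq9000n$.

By \eqref{eq:last} and Markov's inequality, there is a regular outcome with
$$|U_0|\geq n,\qquad v\notin U_0,\qquad e+e^+\leq10^6t.$$
By Chernoff's inequality, we may also require the second regularity condition for pairs involving $v$ or one of these vertices $z(u)$.

The members of $U_0$ are at distance at least $\sqrt\eta$ from one another. So any vertex is $\eta/9$-close to at most one of them. If $v$ is $\eta/9$-close to none, let $U=U_0\cup\{v\}$, with the empty marking. Otherwise let $u\in U_0$ be $\eta/9$-close to $v$, and put $z=z(u)$. Form $U$ from $U_0\cup\{v,z\}$ by deleting the member of $U_0\setminus\{u,z\}$ that is $\eta/9$-close to $z$, if there is one. Mark the couple $u,v$ with hub $z$.

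In both cases $|U|\geq t$, every unmarked pair has $q\geq\eta/9$, and there are at most $e+e^+$ defects. Since $\xi(10^6+2)<1$, Lemma \ref{l3} gives $F\subseteq H$. This contradiction finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Let $H$ be $F$-free with $N$ vertices and $m$ edges. The uniform vector and Theorem \ref{t1} give
$$\frac m{N^3}\leq\mu(H)\leq{t-1\choose3}(t-1)^{-3}.$$
In the other direction, a complete $(t-1)$-partite $3$-graph is $F$-free. Indeed, any $t$ of its vertices include two from one part, and these two lie in no edge. With equal parts it has ${t-1\choose3}(N/(t-1))^3$ edges. This proves the statements on ${\rm ex}(N,F)$ and $\pi(F)$.

Nikiforov \cite{Nik} observed that H\"older's inequality gives
$$\rho_p(H)\leq\rho_1(H)^{1/p}(3m)^{1-1/p}.$$
Since $\rho_1(H)=3\mu(H)$, Theorem \ref{t1} yields \eqref{eq:p}. For a complete $(t-1)$-partite $3$-graph with equal parts, the constant vector gives equality.
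\end{proof}

\end{document}
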